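\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{theoroman}{Theorem}
\renewcommand{\thetheoroman}{\Roman{theoroman}}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\CC}{\overline{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hV}{\widehat V}
\newcommand{\hD}{\widehat D}
\newcommand{\hU}{\widehat U}
\newcommand{\tB}{\widetilde B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\dbad}{\delta_{\operatorname{bad}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
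\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\crt}{cr}
\DeclareMathOperator{\mmod}{mod}

\begin{document}

\title{Statistical properties of rational maps with large multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a rational map has no parabolic cycles and that the multipliers of its repelling cycles tend to infinity, however slowly. We show that it has a super-polynomially mixing invariant probability that is absolutely continuous with respect to the geometric conformal measure. We also show that every rational map of degree~$d$ with a Cremer point, a Siegel disk or a Herman ring has infinitely many repelling cycles whose multipliers are bounded by a constant depending only on~$d$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the ergodic theory of a rational map~$f$ of degree at least two on its Julia set~$J(f)$. The reference measure is a conformal measure whose exponent is the Hausdorff dimension~$\HD(J(f))$. One looks for an invariant probability that is absolutely continuous with respect to it and mixes quickly.

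When~$J(f)$ contains critical points, such measures have been constructed under two kinds of assumptions. The first kind is expansion along critical orbits, see~\cite{Prz98,GraSmi09}. In this direction, Rivera-Letelier and Shen~\cite{RivShe14} obtained super-polynomial mixing for maps that are backward contracting and expanding away from critical points. These include the rational maps without parabolic cycles for which $\sum_n|Df^n(v)|^{-1}$ converges at each critical value~$v$ in~$J(f)$. They also include the at most finitely renormalizable polynomials without indifferent cycles for which $|Df^n(v)|\to\infty$ at each such~$v$.

The second kind is expansion along periodic orbits. By~\cite{PrzRivSmi03}, the multipliers of repelling cycles grow exponentially with the period exactly when~$f$ satisfies the Topological Collet--Eckmann (TCE) condition. By~\cite{PrzRiv07}, there is then an exponentially mixing absolutely continuous invariant measure. Much less is known for slower growth. Rivera-Letelier~\cite{Riv02} proved that a connected polynomial Julia set is locally connected if the repelling cycles of period~$n$ have multipliers of order at least~$n^{5+\eps}$. Przytycki~\cite{Prz05} lowered this to~$n^{3+\eps}$, and treated boundaries of simply connected attracting basins of rational maps. Neither result produces an invariant measure.

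We show that no rate of growth is needed. Put
\[
\chi(f):=\sup\left\{K\ge1:
\begin{array}{l}\text{only finitely many repelling cycles of~$f$}\\
\text{have a multiplier of modulus at most~$K$}\end{array}\right\}.
\]
Thus $\chi(f)=\infty$ means that the repelling multipliers tend to infinity. As in~\cite{RivShe14}, an invariant probability~$\nu$ is \emph{polynomially mixing of exponent~$\gamma$} if
\[
\int\varphi\circ f^n\,\psi\,d\nu-\int\varphi\,d\nu\int\psi\,d\nu=O(n^{-\gamma})
\]
for all bounded~$\varphi$ and H\"older continuous~$\psi$. It is \emph{super-polynomially mixing} if this holds for every~$\gamma>0$.

\begin{theoroman}\label{t:I}
Let~$f$ be a rational map of degree at least two, without parabolic cycles, such that $\chi(f)=\infty$. Then~$J(f)$ carries exactly one conformal measure~$\mu$ of exponent~$\HD(J(f))$. Exactly one invariant probability is absolutely continuous with respect to~$\mu$, and it is super-polynomially mixing.
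\end{theoroman}

Nothing is assumed about critical orbits or renormalization. Theorem~\ref{t:I} applies to the maps of~\cite[Theorem~II]{RivShe14}, see Lemma~\ref{l:BC}, and it applies to TCE maps. Neither of these two classes contains the other: the Fibonacci quadratic polynomial is backward contracting and not TCE, while TCE maps need not be backward contracting~\cite[\S1.2]{Riv07}.

For the geometric conclusions, it is enough that the multipliers eventually exceed a fixed constant. We call~$f$ \emph{infinitely renormalizable} if, for some~$D$, infinitely many iterates of~$f$ have a polynomial-like restriction of degree between~$2$ and~$D$ with connected Julia set.

\begin{theoroman}\label{t:II}
For each~$d\ge2$ there is a constant~$K_d$ such that a rational map~$f$ of degree~$d$ with $\chi(f)>K_d$ has no Cremer points, no Siegel disks and no Herman rings. If in addition~$f$ has no parabolic cycles, then:
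\begin{enumerate}
\item[1.] $f$ is not infinitely renormalizable;
\item[2.] $J(f)$ is locally connected if it is connected;
\item[3.] either $J(f)=\CC$ or $\HD(J(f))<2$.
\end{enumerate}
\end{theoroman}

For maps without parabolic cycles, part~2 replaces the growth rates of~\cite{Riv02,Prz05} by a constant, and it covers the whole Julia set of a rational map. Read in the contrapositive, the theorem is a weak a priori bound that does not depend on the combinatorics. For example, there is one constant~$K$ such that every quadratic polynomial that is infinitely renormalizable, or has an irrationally indifferent cycle, has infinitely many repelling cycles with multiplier of modulus at most~$K$.

Here is the idea of the proofs. To close an orbit into a cycle one needs control of distortion, and distortion is normally controlled by expansion along critical orbits, which we do not have. For finitely renormalizable polynomials the complex bounds of~\cite{KozvSt09} can serve as a starting point, as in~\cite{LiShe10}. No such bounds are known for general rational maps. We use instead an induction on time that runs over all small disks at once, and rests on two observations.

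First, if the successive pull-backs of a disk meet the same critical point twice, then one of the earlier pull-backs returns to the disk. So if returns are strongly contracted up to time~$n$, distortion is controlled up to time~$n+1$. Second, the function $z\mapsto\dist(z,f^m(z))$ has no positive local minimum. So a point that almost returns at time~$m$ is joined to a fixed point of~$f^m$ through points that almost return. The fixed point has a large multiplier, and we show that the resulting contraction propagates back to the original point. This proves that returns to small disks are strongly contracted (Theorem~\ref{t:A}).

From there we derive polynomial shrinking of components (Theorem~\ref{t:B}) and a bound on the badness exponent (Theorem~\ref{t:C}). These two steps are modeled on~\cite[\S\S4--5]{RivShe14}, but they have to be carried out without backward contraction. The inducing theorem of~\cite{RivShe14} then provides the measures. We do not treat interval maps, for which the second observation fails.

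\section{The Main Theorem and its reduction}

\subsection{Statement}
We use the spherical metric $|dz|/(1+|z|^2)$. We write $\Crit(f)$ for the set of critical points and $\Crit'(f):=\Crit(f)\cap J(f)$. A probability~$\mu$ is \emph{conformal of exponent~$t$} if $\mu(f(E))=\int_E|Df|^t\,d\mu$ whenever~$f$ is injective on the Borel set~$E$. For the conical Julia set and the hyperbolic dimension see~\cite[\S2.1]{RivShe14}.

\begin{maintheo}
Given $d\ge2$, $h>0$ and $\gamma>0$ there is~$K$ with the following property. Let~$f$ be a rational map of degree~$d$ without parabolic cycles, with $\HD(J(f))\ge h$ and $\chi(f)>K$. Then:
\begin{enumerate}
\item[1.] The Hausdorff, box and hyperbolic dimensions of~$J(f)$ coincide, and they are less than~$2$ unless $J(f)=\CC$. There is an ergodic conformal measure~$\mu$ of exponent~$\HD(J(f))$, carried by the conical Julia set, with $\HD(\mu)=\HD(J(f))$. Every other conformal measure on~$J(f)$ has a larger exponent.
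\item[2.] Exactly one invariant probability is absolutely continuous with respect to~$\mu$. It is polynomially mixing of exponent~$\gamma$.
\end{enumerate}
\end{maintheo}

\subsection{Three intermediate results}
A \emph{pull-back of order~$n$} of an open set is a component of its preimage by~$f^n$. It is \emph{univalent} if~$f^n$ is injective on it.

\begin{theoalph}[Contraction of returns]\label{t:A}
Given $d\ge2$ and $\eps>0$ there is~$K$ such that the following holds for every rational map~$f$ of degree~$d$ with $\chi(f)>K$.
\begin{enumerate}
\item[1.] The map~$f$ has no Cremer points, Siegel disks or Herman rings.
\item[2.] If~$f$ has no parabolic cycles, there are $m_0\ge1$ and $\rho_0>0$ such that for $x\in J(f)$ and $r\le\rho_0$, every pull-back of~$B(x,r)$ of order at least~$m_0$ that meets~$B(x,r)$ has diameter at most~$\eps r$.
\end{enumerate}
\end{theoalph}

Conversely, letting $r\to0$ at a periodic point shows that the conclusion of part~2 implies $\chi(f)\ge2/\eps$. So, for maps without parabolic cycles, $\chi(f)=\infty$ is equivalent to the validity of that conclusion for every~$\eps$.

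The remaining definitions are those of~\cite[\S2]{RivShe14}. The map~$f$ is \emph{expanding away from critical points} if, for each neighborhood of~$\Crit'(f)$, it is uniformly expanding on the set of points of~$J(f)$ whose orbits avoid that neighborhood. It satisfies the \emph{Polynomial Shrinking Condition with exponent~$\beta$} if, for some~$r>0$, the pull-backs of order~$n$ of the disks~$B(x,r)$ with $x\in J(f)$ have diameter~$O(n^{-\beta})$, uniformly in~$x$.

\begin{theoalph}\label{t:B}
Given $d\ge2$ and $\beta>0$ there is~$K$ such that every rational map of degree~$d$ without parabolic cycles and with $\chi(f)>K$ is expanding away from critical points, satisfies the Polynomial Shrinking Condition with exponent~$\beta$, and is not infinitely renormalizable.
\end{theoalph}

\begin{defi}
A \emph{nice set} is a union~$V$ of disjoint topological disks $V^c\ni c$, one for each $c\in\Crit'(f)$, such that $f^n(\partial V)\cap V=\emptyset$ for all $n\ge1$, and such that~$\overline V$ avoids the critical and periodic orbits of the Fatou set. It is \emph{symmetric} if $f(\partial V^c)\subset\partial f(V^c)$ for each~$c$. A \emph{(symmetric) nice couple} is a pair $(\hV,V)$ of (symmetric) nice sets with $\overline V\subset\hV$ and $f^n(\partial V)\cap\hV=\emptyset$ for all $n\ge1$.

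A pull-back~$W$ of~$V$ of order $n\ge1$ is \emph{bad} if it lies in no univalent pull-back of~$V$ of order between~$1$ and~$n$. The \emph{badness exponent} $\dbad(f)$ is the infimum of those $t>0$ for which some nice set~$V$ satisfies
\[
\sum_{n\ge1}\ \sum_{W\text{ bad of order }n}\deg(f^n|W)\,\diam(W)^t<\infty .
\]
\end{defi}

Two pull-backs of a nice set are always nested or disjoint.

\begin{theoalph}\label{t:C}
Given $d\ge2$ and $t>0$ there is~$K$ such that every rational map of degree~$d$ without parabolic cycles, with $\Crit'(f)\ne\emptyset$ and $\chi(f)>K$, has arbitrarily small symmetric nice couples and satisfies $\dbad(f)\le t$.
\end{theoalph}

Theorem~\ref{t:A} is proved in~\S\ref{s:returns}, Theorem~\ref{t:B} in~\S\ref{s:shrinking}, and Theorem~\ref{t:C} in~\S\ref{s:bad}.

\subsection{Deduction of the main results}
We use two published results.

\begin{fact}[{\cite[Theorems~C and~F, Corollary~D]{RivShe14}}]\label{f:RS}
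Let~$f$ be a rational map without indifferent cycles and with $\Crit'(f)\ne\emptyset$. Suppose that~$f$ is expanding away from critical points, has arbitrarily small symmetric nice couples, and satisfies the Polynomial Shrinking Condition with exponent~$\beta$. If $\beta\,(\HD(J(f))-\dbad(f))>\gamma+2$ with $\gamma>0$, then the two conclusions of the Main Theorem hold.
\end{fact}

The uniqueness of the invariant probability in this statement comes from the ergodicity of~$\mu$.

\begin{fact}[{\cite[Theorem~2]{Mih11}}]\label{f:Mih}
If a rational map satisfies the Polynomial Shrinking Condition with an exponent larger than~$1$ and its Julia set is connected, then its Julia set is locally connected.
\end{fact}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{t:A}, $f$ has no indifferent cycles. If $\Crit'(f)=\emptyset$, then~$f$ is hyperbolic and the result is classical. Otherwise, apply Theorem~\ref{t:B} with $\beta=2(\gamma+3)/h$, Theorem~\ref{t:C} with $t=h/2$, and then Fact~\ref{f:RS}.
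\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:I} and~\ref{t:II}]
Since $\HD(J(f))>0$, Theorem~\ref{t:I} is the Main Theorem applied for every~$\gamma$. The first assertion of Theorem~\ref{t:II} is part~1 of Theorem~\ref{t:A}. Parts~1 and~2 follow from Theorem~\ref{t:B} with $\beta=2$ and Fact~\ref{f:Mih}. Part~3 is trivial if $\HD(J(f))<1$, and otherwise follows from the Main Theorem with $h=\gamma=1$.
\end{proof}

We close this section by comparing our hypothesis with that of~\cite{RivShe14}. Let~$\tB(c,\delta)$ be the component of $f^{-1}(B(f(c),\delta))$ containing~$c$. The map~$f$ is \emph{backward contracting} if for every $r>1$, all small $\delta>0$ and all $c\in\Crit'(f)$, each pull-back of~$\tB(c,r\delta)$ within distance~$\delta$ of a critical value has diameter less than~$\delta$.

\begin{lemm}\label{l:BC}
If~$f$ has no indifferent cycles, is backward contracting and is expanding away from critical points, then $\chi(f)=\infty$.
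\end{lemm}

\begin{proof}
Fix a large~$r$. Given a repelling cycle of period~$n$, let~$\delta$ be the largest number such that the cycle avoids $\tB(c,2\delta)$ for all $c\in\Crit'(f)$. If~$\delta$ is bounded from below, the multiplier is exponentially large in~$n$. So suppose that~$\delta$ is small, and let~$z$ be a point of the cycle on $\partial\tB(c,2\delta)$. Pull~$\tB(c,r\delta)$ back along the cycle. A pull-back of positive order containing a critical point~$c'$ would lie in~$\tB(c',\delta)$, against the choice of~$\delta$. So the pull-back of order~$n$ containing~$z$ is univalent and omits~$c$. By Koebe's theorem $|Df^n(z)|\ge Cr^{1/\deg f}$, with~$C$ independent of~$r$ and of the cycle.
\end{proof}

\section{Preliminaries}

From now on~$f$ is a rational map of degree $d\ge2$, and $p:=2d-2$. For background see~\cite{Mil06}.

\subsection{Chains and criticality}
We write $z_n:=f^n(z)$, and $W_n(z,r)$ for the pull-back of~$B(z_n,r)$ of order~$n$ that contains~$z$. The \emph{chain} of a pull-back~$W$ of order~$n$ is the sequence $W,f(W),\dots,f^{n-1}(W)$. The \emph{criticality} $\crt(W)$ is the number of pairs $(j,c)$ with $0\le j<n$ and $c\in\Crit(f)\cap f^j(W)$. We call~$W$ \emph{simple} if no critical point belongs to two members of its chain. In that case $\crt(W)\le p$.

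Fix $\eta_0\in(0,1/10)$ such that every component of the preimage of a topological disk of diameter at most~$\eta_0$ is a topological disk of diameter at most~$1/2$. If~$W$ is a pull-back of order~$n$ of a topological disk and $f(W),\dots,f^n(W)$ have diameter at most~$\eta_0$, then
\begin{equation}\label{e:degree}
W\text{ is a topological disk and }\deg(f^n|W)\le d^{\crt(W)}.
\end{equation}

\subsection{Distortion and moduli}
The next lemma is standard, compare~\cite{CarJonYoc94}.

\begin{lemm}\label{l:dist}
For each $D\ge1$ there is $C_D\ge1$ with the following property. Suppose that $r\le1/10$ and that $W_n(z,3r)$ is a topological disk of diameter at most~$1/2$ on which~$f^n$ has degree at most~$D$. Put $W:=W_n(z,2r)$. Then:
\begin{enumerate}
\item[1.] for $w\in W$ we have $B(w,\diam(W)/C_D)\subset W_n(z,3r)$ and $|Df^n(w)|\le C_Dr/\diam(W)$;
\item[2.] for each connected set $E\subset W$,
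\[
C_D^{-1}\,\frac{\diam f^n(E)}{r}\le\frac{\diam E}{\diam W}\le C_D\left(\frac{\diam f^n(E)}{r}\right)^{1/D}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
In uniformizing coordinates, $f^n$ restricted to $U:=W_n(z,3r)$ is a Blaschke product~$b$ of degree at most~$D$. The pseudo-hyperbolic distance from~$b(w)$ to a point~$y$ is the product of the distances from~$w$ to the preimages of~$y$. So a set whose image has pseudo-hyperbolic diameter $t<1$ is covered by~$D$ pseudo-hyperbolic disks of radius~$t^{1/D}$. Together with the Schwarz lemma, this bounds the hyperbolic diameter of~$W$ in~$U$ from above and below, and gives part~2 for hyperbolic diameters. By Koebe's theorem, the distance to~$\partial U$ is comparable to~$\diam(W)$ on~$W$, and the hyperbolic distance on~$W$ is comparable to $\dist/\diam(W)$. Both parts follow.
\end{proof}

For topological disks $U\Subset V$ of diameter at most~$1/2$, let $\mmod(V;U)$ be the supremum of the moduli of the annuli separating~$U$ from~$\partial V$, where $\{1<|z|<R\}$ has modulus~$\log R$. We use three classical properties, see~\cite[\S3.3]{RivShe14}. The modulus is superadditive on nested disks. It is divided by at most~$D$ on pulling back by a proper map of degree~$D$ between disks. Finally, $\diam U\le C_0e^{-\mmod(V;U)}\diam V$ for a universal constant~$C_0$.

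\subsection{Admissible disks}\label{ss:admissible}
We have to keep our disks away from the non-repelling cycles, which are finite in number.

Let~$T$ be an open neighborhood of the attracting cycles such that~$\overline T$ lies in their basins and $f(\overline T)\subset T$. It is empty if there are no attracting cycles. Note that $z_n\notin T$ implies $z_i\notin T$ for $i\le n$. Some neighborhood of~$\overline T$ is mapped by all positive iterates into one compact subset of~$T$. So there is $\eps_T>0$ such that
\begin{equation}\label{e:trap}
\text{if $m\ge1$ and $\dist(w,w_m)\le\eps_T$, then $B(w,\eps_T)\cap\partial T=\emptyset$.}
\end{equation}
In particular, attracting periodic points are at distance at least~$\eps_T$ from $\CC\setminus T$.

Let~$Z$ be the set of indifferent periodic points. For $\zeta\in Z$ let~$k_\zeta$ be the largest multiplicity of~$\zeta$ as a fixed point of an iterate of~$f$. It is finite, and equals~$1$ unless~$\zeta$ is parabolic. Choose two univalent inverse branches of an iterate of~$f$ that map a disk to subdisks with disjoint closures inside it. Let~$\Lambda$ be their limit Cantor set and~$\sigma$ the Bernoulli measure on~$\Lambda$ with equal weights. Then
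\begin{equation}\label{e:Lambda}
\min_\Lambda|Df^m|\to\infty\quad\text{as }m\to\infty .
\end{equation}
The $\sigma$-measure of a disk is bounded by a positive power of its radius, up to a constant, so~$\sigma$ has a continuous logarithmic potential. Write $[z,w]=\sin\dist(z,w)$ for the chordal distance, and put
\[
\phi(z):=\prod_{\zeta\in Z}\left([z,\zeta]\,\exp\left(-\int\log[z,\xi]\,d\sigma(\xi)\right)\right)^{k_\zeta}.
\]
The function~$\phi$ is continuous and vanishes exactly on~$Z$. Its logarithm is harmonic off $Z\cup\Lambda$, and near $\zeta\in Z$ it differs from $k_\zeta\log|z-\zeta|$ by a harmonic function. If $Z=\emptyset$, then $\phi\equiv1$.

\begin{defi}
Given $\rho>0$, a disk~$B(x,r)$ is \emph{admissible} if $x\notin T$ and $0<r\le\rho\,\phi(x)$. A pull-back is admissible if it is a pull-back of an admissible disk.
\end{defi}

We always take~$\rho$ so small that $100\rho\max\phi\le\min\{\eps_T,\eta_0\}$ and
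\begin{equation}\label{e:slow}
0.99\le\phi(y)/\phi(x)\le1.01\quad\text{for $x\notin Z$ and }\dist(x,y)\le100\rho\,\phi(x).
\end{equation}
Then every periodic point in an admissible disk is repelling. The following is a variant of a lemma of Ma\~n\'e~\cite{Man93,ShiTan00}.

\begin{lemm}\label{l:Mane}
Given $\kappa\ge0$ and $\eta\in(0,\eta_0]$, the following holds for all small~$\rho$.
\begin{enumerate}
\item[1.] No iterate of~$f$ maps a disk of radius~$\eta$ into an admissible disk.
\item[2.] If $W_n(z,4r)$ is admissible and has criticality at most~$\kappa$, then $W_n(z,3r)$ is a topological disk of diameter at most~$\eta$, on which~$f^n$ has degree at most~$d^\kappa$.
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1}
Otherwise there are a disk~$\Delta$, numbers $\rho_k\to0$ and points $x_k\notin T$ converging to a point~$x$, such that $f^{n_k}(\Delta)\subset B(x_k,\rho_k\phi(x_k))$. Then $n_k\to\infty$ and~$\Delta$ lies in the Fatou set. The limit of~$f^{n_k}$ on~$\Delta$ is the constant $x\notin T$. By Sullivan's theorem and the classification of periodic components, $\Delta$ lies in a parabolic basin and $x\in Z$. Shrink~$\Delta$ and pass to a subsequence, so that $f^{n_k}(\Delta)$ tends to~$x$ along one attracting direction. In a sector around this direction, the derivative of the Fatou coordinate~$\Phi$ is comparable to~$1/\phi$. So $\diam\Phi(f^{n_k}(\Delta))=O(\rho_k)$. This is absurd, since these sets are translates of one open set.

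\partn{2}
The map~$f^n$ has at most~$\kappa$ critical values on $W_n(z,4r)$. Choose $s\in(3r,4r)$ such that the $cr$-neighborhood of the circle $\partial B(z_n,s)$ lies in~$B(z_n,4r)$ and avoids them, where $c>0$ depends only on~$\kappa$. We show by induction on $j\le n$ that $U_j:=W_j(z_{n-j},s)$ has diameter at most~$\eta$. In view of~\eqref{e:degree}, this proves the assertion.

If this holds for smaller indices, then~$U_j$ is a topological disk on which~$f^j$ has degree at most~$d^\kappa$. So~$\partial U_j$ is a Jordan curve covered by a bounded number of sets~$\psi(\Delta)$. Here~$\Delta$ is a disk of radius~$cr/2$ centered on the circle, and~$\psi$ is a univalent branch of~$f^{-j}$ on the concentric disk of radius~$cr$. Given $\eps>0$, part~1 shows that for small~$\rho$ neither~$U_j$ nor the image of~$\psi$ contains a disk of radius~$\eps$. By Koebe's theorem $\diam\psi(\Delta)=O(\eps)$, so $\diam\partial U_j=O(\eps)$, with constants depending only on~$d$ and~$\kappa$. As~$U_j$ contains no disk of radius~$\eps$, it is the small side of this curve. Hence $\diam U_j\le\eta$ if~$\eps$ is small enough.
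\end{proof}

\section{Contraction of returns}\label{s:returns}

In this section we prove Theorem~\ref{t:A}. The constants are chosen in the following order. First come those that depend only on~$d$:
\[
N:=d^p,\quad L_0:=\lceil8(2C_N^2)^N\rceil,\quad L:=11L_0,\quad
\alpha:=\frac{\log2}{\log L}\le\frac1N,\quad k_0:=\lceil3/\alpha\rceil .
\]
Let~$P$ be an integer such that each disk~$B$ of radius $r\le1/10$ is covered by~$P$ disks of radius~$r/(4L)$ centered in~$B$. One more constant $M=M(d)\ge1$ appears in~\eqref{e:Harnack} below.

Next, take any $q>0$ so small that, with $\theta:=NPq$,
\begin{equation}\label{e:q}
\theta\le\frac1{2L},\qquad 8(40+9L)\,\theta^3\le q^2,\qquad 320\,L\,M^{16L+1}q\le1 .
\end{equation}
Put $K:=M/q^2$ and assume that $\chi(f)>K$. By this assumption and~\eqref{e:Lambda}, there is $m_0\ge2$ such that
\begin{equation}\label{e:seed}
\text{for $m\ge m_0$, $|Df^m|>K$ on~$\Lambda$ and at every repelling fixed point of~$f^m$.}
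\end{equation}
Choose $\eta>0$ such that $2NP\eta$ is smaller than~$\eta_0$, and smaller than $\dist(c,f^m(c))$ for every non-periodic critical point~$c$ and every $1\le m<m_0$. Finally, choose~$\rho$ so that Lemma~\ref{l:Mane} holds for this~$\eta$ and $\kappa=pk_0$.

We prove the following property by induction on~$n$.

\begin{quote}
$(\cL_n)$ If~$W$ is a non-simple pull-back of order $j\le n$ of an admissible disk~$B(x,r)$, then there is $0<i<j$ such that~$f^i(W)$ is simple, meets~$B(x,r)$, and has diameter at most~$\theta r$.
\end{quote}

Property~$(\cL_1)$ is vacuous. Throughout \S\S\ref{ss:loops} and~\ref{ss:closing} we assume~$(\cL_n)$.

\subsection{Removing loops}\label{ss:loops}
If $W_j(z,r)$ is admissible and non-simple, with $j\le n$, then~$(\cL_n)$ gives $i<j$ such that
\begin{equation}\label{e:remove}
\begin{gathered}
W_j(z,r)\subset W_i(z,\theta r),\qquad\dist(z_i,z_j)\le2r,\\
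\crt W_j(z,r)\le p+\crt W_i(z,\theta r).
\end{gathered}
\end{equation}
By~\eqref{e:slow}, $W_i(z,\theta r)$ is again admissible.

\begin{lemm}\label{l:spread}
Let $j\le n$ and $k\ge1$, and suppose that $W_j(z,L^kr)$ is admissible. Then there is $0\le i\le j$ such that
\[
f^i\big(B(z,2^k\diam W_j(z,r))\big)\subset B(z_j,L^kr).
\]
\end{lemm}

\begin{proof}
All the pull-backs used below come from disks of radius at most~$L^kr/2$ centered in $B(z_j,L^kr)$ and outside~$T$, so they are admissible.

If $W_i(z,L_0s)$ is simple, it contains $B(z,2\diam W_i(z,s))$. This follows from Lemmas~\ref{l:Mane} and~\ref{l:dist}, applied with radius~$L_0s/4$, and from the choice of~$L_0$. Start with $(i,s)=(j,r)$. As long as $W_i(z,L_0s)$ is not simple, apply~\eqref{e:remove} to it and replace $(i,s)$ by $(i',\theta L_0s)$, where~$i'$ is the new order. At each step the set~$W_i(z,s)$ grows, the order~$i$ decreases, the radius~$s$ is at least halved, and~$z_i$ moves by at most~$2L_0s$. So the process stops, and then $\dist(z_i,z_j)\le4L_0r$ and
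\begin{equation}\label{e:one step}
f^i\big(B(z,2\diam W_j(z,r))\big)\subset B(z_i,L_0s)\subset B(z_j,5L_0r).
\end{equation}
This settles the case $k=1$.

Now suppose that $f^i(B(z,\tau))\subset B(z_j,R)$. Then $\diam W_i(z,2R)\ge\tau$. Applying~\eqref{e:one step} to~$W_i(z,2R)$, we get $i'\le i$ with $f^{i'}(B(z,2\tau))\subset B(z_j,LR)$. The lemma follows by induction on~$k$.
\end{proof}

\begin{lemm}\label{l:Holder}
Let $j\le n$ and suppose that $W_j(z,R)$ is admissible.
\begin{enumerate}
\item[1.] For $r\le R/L$,
\[
\diam W_j(z,r)\le2\,(r/R)^\alpha\min\{\eta,\ 2R+\dist(z,z_j)\}.
\]
\item[2.] If $k\ge1$ and $\crt W_j(z,R)>pk$, then
\[
\diam W_j(z,R)\le4\,\theta^{\alpha k}\,(5R+\dist(z,z_j)).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1}
Let $k\ge1$ be maximal with $L^kr\le R$, so that $2^k\ge\frac12(R/r)^\alpha$. Put $\tau:=2^k\diam W_j(z,r)$. By Lemma~\ref{l:spread}, some iterate~$f^i$ maps~$B(z,\tau)$ into~$B(z_j,R)$. Hence $\tau\le\eta$ by Lemma~\ref{l:Mane}. If we had $\tau>2R+\dist(z,z_j)$, then~$f^i$ would map $B(z_j,2R)$ into $B(z_j,R)$. This would give an attracting periodic point in an admissible disk, which is impossible.

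\partn{2}
We can apply~\eqref{e:remove} $k$ times in succession. This gives $W_j(z,R)\subset W_i(z,\theta^kR)$ with $\dist(z_i,z_j)\le4R$. Now apply part~1 to the admissible pull-back $W_i(z,R/2)$, with $r=\theta^kR$.
\end{proof}

\subsection{The closing argument}\label{ss:closing}
This is the only place where the multipliers are used.

\begin{prop}\label{p:closing}
Assume~$(\cL_n)$. Let $m_0\le m\le n$, $z\notin T$ and $0<a\le\rho\,\phi(z)/L$. If $\dist(z,z_m)\le6La$, then $\diam W_m(z,a)\le qa$.
\end{prop}

\begin{proof}
Put $\tau:=a/\phi(z)$, and for $w\notin Z$ put
\[
a(w):=\tau\,\phi(w),\qquad
\omega(w):=\max\left\{q^2,\ \frac{\diam W_m(w,a(w))}{a(w)}\right\}.
\]
We must show that $\omega(z)\le q$. Call~$w$ \emph{returning} if $w\notin T\cup Z$ and $\dist(w,w_m)\le9La(w)$. For such a point, $W_m(w,8a(w))$ is admissible by~\eqref{e:trap} and~\eqref{e:slow}.

\partn{1}
We first show that there is $M=M(d)$ such that, for every returning point~$w$,
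\begin{equation}\label{e:Harnack}
M^{-1}\le\omega(w')/\omega(w)\le M\quad\text{for }w'\in W_m(w,a(w))\cap B(w,a(w)),
\end{equation}
and
\begin{equation}\label{e:derivative}
\text{if $|Df^m|>K$ at some point of $W_m(w,a(w))$, then $\omega(w)=q^2$.}
\end{equation}
Note that both $W_m(w,a(w))$ and $W_m(w',a(w'))$ lie in $W:=W_m(w,4a(w))$.

If $\crt W_m(w,8a(w))>pk_0$, then part~2 of Lemma~\ref{l:Holder} and~\eqref{e:q} give $\diam W\le q^2a(w)/2$. In this case $\omega(w)=\omega(w')=q^2$.

Otherwise Lemmas~\ref{l:Mane} and~\ref{l:dist} apply, with $r=2a(w)$ and $D=d^{pk_0}$. Both pull-backs then have diameter comparable to~$\diam W$, which gives~\eqref{e:Harnack}. Moreover, if $\omega(w)>q^2$, then $|Df^m|\le2C_D/\omega(w)$ on~$W$. This is at most $K=M/q^2$ once $M\ge2C_D$, which gives~\eqref{e:derivative}.

\partn{2}
Put $v(w):=[w,w_m]/\phi(w)$. By the definition of the numbers~$k_\zeta$, this extends to a continuous function $\CC\to[0,\infty]$ that does not vanish on~$Z$. In a coordinate in which~$w$ and~$w_m$ are finite,
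\[
\log[w,w_m]=\log|f^m(w)-w|-\tfrac12\log(1+|w|^2)-\tfrac12\log(1+|f^m(w)|^2).
\]
So $\log[w,w_m]$ is strictly superharmonic away from the fixed points of~$f^m$. Likewise, $\log v$ is strictly superharmonic near each point outside~$\Lambda$ at which it is finite, including such points of~$Z$.

Let~$\Omega$ be the component of $\{v<7L\tau\}$ that contains~$z$. For $w\in\Omega\setminus Z$ we have $\dist(w,w_m)\le8La(w)$. By~\eqref{e:trap}, $\Omega$ avoids~$\partial T$, and hence avoids~$T$. So $\Omega\setminus Z$ is a connected set of returning points.

The minimum of~$v$ on~$\overline\Omega$ is attained at a point $w_*\in\Omega$. By superharmonicity, either $w_*\in\Lambda$ or $v(w_*)=0$. In the second case~$w_*$ is a fixed point of~$f^m$ outside $T\cup Z$, so it is repelling. In both cases, \eqref{e:seed} and~\eqref{e:derivative} give $\omega(w_*)=q^2$.

\partn{3}
Put $\ell:=16L$. We claim that
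\begin{equation}\label{e:gap}
\text{if $w\in\Omega\setminus Z$ and $\omega(w)\le q$, then $\omega(w)\le M^\ell q^2$.}
\end{equation}
Write $b:=a(w)$. Cut the geodesic segment from~$w_m$ to~$w$ into~$\ell$ arcs of length at most~$b/2$, and lift it by~$f^m$ starting at~$w$. Let $y^0=w,y^1,\dots,y^\ell$ be the endpoints of the lifted arcs. We check by induction on~$t$ that
\[
\omega(y^t)\le M^tq,\qquad\dist(y^t,w)\le2tM^\ell qb\le b/10 .
\]
Indeed, these bounds imply that~$y^t$ is returning and that $W_m(y^t,a(y^t))$ has diameter at most $2M^\ell qb\le b/10$. This set contains the next lifted arc, so~\eqref{e:Harnack} gives the bounds for~$t+1$.

Let $y:=y^\ell$ and $U:=W_m(y,a(y))$. Then $f^m(y)=w$, the set~$U$ lies within distance~$b/5$ of~$w$, and~$f^m$ maps~$\partial U$ into $\partial B(w,a(y))$. So $\dist(\xi,f^m(\xi))$ exceeds~$b/2$ for $\xi\in\partial U$, while it is at most~$b/10$ for $\xi=y$. By superharmonicity, $f^m$ has a fixed point in~$U$. This point lies in an admissible disk, so it is repelling. By~\eqref{e:seed} and~\eqref{e:derivative}, $\omega(y)=q^2$. Applying~\eqref{e:Harnack} along $y^0,\dots,y^\ell$ gives $\omega(w)\le M^\ell q^2$, as claimed.

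\partn{4}
By~\eqref{e:q} we have $M^{\ell+1}q^2\le q$. So~\eqref{e:Harnack} and~\eqref{e:gap} show that the set $\{\omega\le q\}$ is both open and closed in $\Omega\setminus Z$. It contains~$w_*$, and therefore it contains~$z$.
\end{proof}

\subsection{The induction step}

\begin{prop}\label{p:step}
Property~$(\cL_n)$ implies~$(\cL_{n+1})$.
\end{prop}

\begin{proof}
Let~$W$ be a non-simple pull-back of order $j\le n+1$ of an admissible disk $B=B(x,r)$. Let $U_t:=f^{j-t}(W)$, which is a pull-back of~$B$ of order~$t$. Let~$k'$ be the least order for which~$U_{k'}$ is not simple. Then some critical point~$c$ belongs to both~$U_{k'}$ and~$U_k$, where $1\le k<k'$. Put $m:=k'-k$. Applying~$f^k$ and~$f^m$ to~$U_{k'}$, we get
\begin{equation}\label{e:loop}
f^k(c)\in U_m\cap B\qquad\text{and}\qquad c,\ f^m(c)\in U_k .
\end{equation}
Both~$f^k(c)$ and~$f^{k'}(c)$ lie in~$B$, so $B(x,2r)$ is disjoint from~$T$ by~\eqref{e:trap}. Also, $c$ is not periodic, because~$B$ contains no attracting periodic point.

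Put $a:=r/(2L)$ and cover~$B$ by~$P$ connected sets of the form $B\cap B(y,a/2)$. Call \emph{tiles} of~$U_t$ the components in~$U_t$ of the preimages of these sets by~$f^t$. A tile is contained in~$W_t(w,a)$ for each of its points~$w$. For $t<k'$ we have $t\le n$, so every tile has diameter at most~$2\eta$, by part~1 of Lemma~\ref{l:Holder} with $R=r/2$. By~\eqref{e:degree} and induction on $t<k'$, the map~$f^t$ has degree at most~$N$ on~$U_t$, the set~$U_t$ has at most~$NP$ tiles, and $\diam U_t\le2NP\eta<\eta_0$. Taking $t=k$ and using~\eqref{e:loop} and the choice of~$\eta$, we obtain $m\ge m_0$.

If a tile of~$U_m$ contains a point $w\in B(x,2r)$, then $\dist(w,w_m)<3r=6La$. By Proposition~\ref{p:closing}, this tile has diameter at most~$qa$. Now~$U_m$ is connected, meets~$B$, and is the union of at most~$NP$ open tiles. Since $NPqa<r$, all of its tiles meet~$B(x,2r)$. Hence $\diam U_m\le NPqa\le\theta r$. The set $U_m=f^{j-m}(W)$ is simple because $m<k'$, so~$(\cL_{n+1})$ holds with $i=j-m$.
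\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
By Proposition~\ref{p:step}, $(\cL_n)$ holds for all~$n$. So Lemmas~\ref{l:spread} and~\ref{l:Holder} and Proposition~\ref{p:closing} hold with no restriction on the order. Let $x\notin T\cup Z$ and $r\le\rho\,\phi(x)/(4L)$, and let~$W$ be a pull-back of~$B(x,r)$ of order $m\ge m_0$ that contains a point $z\in B(x,r)$. Then $W\subset W_m(z,2r)$, and $z\notin T$ by~\eqref{e:trap}. So Proposition~\ref{p:closing} gives
\begin{equation}\label{e:return}
\diam W\le2qr .
\end{equation}
In particular, no iterate~$f^m$ with $m\ge m_0$ maps~$B(x,r/2)$ into~$B(x,r)$.

This excludes Herman rings, on which arbitrarily high iterates are close to the identity. Suppose that~$\zeta$ is an irrationally indifferent periodic point. Near~$\zeta$ the function~$\phi$ is comparable to the distance to~$\zeta$. Choose $m\ge m_0$ such that~$f^m$ fixes~$\zeta$ with a multiplier close enough to~$1$. Then for~$x$ close to~$\zeta$ and $r=\rho\,\phi(x)/(4L)$, the map~$f^m$ sends~$B(x,r/2)$ into~$B(x,r)$, a contradiction. This proves part~1.

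If~$f$ has no parabolic cycles, it follows that $Z=\emptyset$ and $\phi\equiv1$. Part~2 is then~\eqref{e:return}, with $q\le\eps/2$.
\end{proof}

\section{Shrinking of pull-backs}\label{s:shrinking}

This section contains the proof of Theorem~\ref{t:B}. For the rest of the paper we keep the setting of~\S\ref{s:returns} and assume that~$f$ has no parabolic cycles. Thus $\phi\equiv1$ and the Fatou set consists of attracting basins. By Lemma~\ref{l:Holder}, all pull-backs of admissible disks of radius at most~$\rho/L$ have diameter at most $2\eta<\eta_0$, so~\eqref{e:degree} applies to them.

Fix $\rho_1\le\rho/(8L)$, smaller than $\diam(J(f))/8$, such that the $8\rho_1$-neighborhood of~$J(f)$ avoids~$T$ and the orbits of the critical points in the Fatou set. Put
\[
\Theta_n:=\sup_{z\in J(f)}\diam W_n(z,\rho_1).
\]

\begin{lemm}\label{l:uniform}
We have $\Theta_n\to0$ as $n\to\infty$.
\end{lemm}

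\begin{proof}
Fix $k\ge1$ and let $z\in J(f)$. If $\crt W_n(z,2\rho_1)>pk$, then $\diam W_n(z,\rho_1)=O(\theta^{\alpha k})$ by Lemma~\ref{l:Holder}. Otherwise, Lemma~\ref{l:dist} shows that~$f^n$ maps the disk of radius $\diam W_n(z,\rho_1)/C_{d^{pk}}$ around~$z$ into a disk of radius~$2\rho_1$. For each $\eps>0$ and all large~$n$, the image by~$f^n$ of any disk of radius~$\eps$ centered on~$J(f)$ contains~$J(f)$. So in this second case the diameter tends to zero, uniformly in~$z$. Thus $\limsup\Theta_n=O(\theta^{\alpha k})$ for every~$k$.
\end{proof}

The next lemma adapts the dichotomy used in~\cite[\S4]{RivShe14}. We will need it at small scales too, so it is stated in a relative form.

\begin{lemm}\label{l:telescope}
Given $\beta>0$ there is a constant~$C(\beta)$, depending only on~$d$ and~$\beta$, such that the following holds if $\theta^\alpha\le d^{-2p\beta}$. Let $R\le\rho/L$, $j\ge1$ and $0=t_0<\dots<t_j$. Suppose that $z_{t_j}\notin T$ and that
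\[
\diam W_{t_{i+1}-t_i}(z_{t_i},R)\le R/2\quad\text{for }0\le i<j .
\]
Then
\[
\diam W_{t_j}(z,R)\le C(\beta)\,j^{-\beta}\,\big(R+\max_i\dist(z,z_{t_i})\big).
\]
\end{lemm}

\begin{proof}
Put $W^i:=W_{t_i}(z,R)$ and $\kappa:=\max_i\crt W^i$. By hypothesis $W^{i+1}\subset W_{t_i}(z,R/2)$, so $\mmod(W^i;W^{i+1})\ge d^{-\kappa}/2$. If $d^\kappa\le\sqrt j$, adding these moduli gives $\diam W^j\le2C_0R\,e^{-\sqrt j/2}$, which suffices.

Otherwise put $k:=\lceil\kappa/p\rceil-1$ and choose~$i$ with $\crt W^i=\kappa>pk$. Then
\[
\diam W^j\le20\,\theta^{\alpha k}\,(R+\dist(z,z_{t_i})).
\]
For $k\ge1$ this follows from $W^j\subset W^i$ and part~2 of Lemma~\ref{l:Holder}. For $k=0$ it follows from $W^j\subset W^0$. Finally, $k\ge\frac{\log j}{2p\log d}-1$, so $\theta^{\alpha k}\le d^{2p\beta}j^{-\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Take~$q$ so small that $\theta^\alpha\le d^{-2p\beta}$.

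\partn{1}
By Lemma~\ref{l:uniform} there is~$n_1$ with $\Theta_n\le\rho_1/2$ for $n\ge n_1$. Given $n\ge n_1$, cut~$[0,n]$ into $\lfloor n/n_1\rfloor$ blocks of length at least~$n_1$. Lemma~\ref{l:telescope} with $R=\rho_1$ gives $\Theta_n=O(n^{-\beta})$.

\partn{2}
Consider the points $z\in J(f)$ whose orbits avoid a given neighborhood of~$\Crit'(f)$. By part~1 of Lemma~\ref{l:Holder}, there is $r\in(0,\rho_1]$ such that, for all these points and all~$n$, the chain of~$W_n(z,r)$ contains no critical point. These pull-backs are univalent and have diameter at most~$\Theta_n$. By the Schwarz lemma, there is one~$n$ with $|Df^n(z)|\ge2$ for all such~$z$. So~$f$ is expanding away from critical points.

\partn{3}
Let~$g$ be a polynomial-like restriction of~$f^s$ of degree $D\ge2$, with connected Julia set $J(g)\subset J(f)$. We show that $4D\Theta_s>\rho_1$. Since $\Theta_s\to0$, this proves that~$f$ is not infinitely renormalizable.

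Suppose that $4D\Theta_s\le\rho_1$. Take a Jordan curve~$\Gamma_0$ surrounding the filled Julia set of~$g$, so close to it that all the curves $\Gamma_k:=g^{-k}(\Gamma_0)$ lie in the $\rho_1/2$-neighborhood of~$J(g)$. Let~$n_k$ be the least number of consecutive arcs of diameter at most~$\rho_1/2$ into which~$\Gamma_k$ can be cut. Lifting these arcs cuts~$\Gamma_{k+1}$ into~$Dn_k$ arcs of diameter at most~$\Theta_s$. Grouping them~$2D$ at a time gives $n_{k+1}\le\lceil n_k/2\rceil$. So $n_k=1$ for large~$k$. As~$\Gamma_k$ converges to~$J(g)$, we get $\diam J(g)\le\rho_1/2$. But~$J(g)$ is connected and invariant by~$f^s$, so $\diam J(g)\le\Theta_{ks}$ for every~$k$. Hence~$J(g)$ is a point, which is absurd.
\end{proof}

\section{Nice couples and the badness exponent}\label{s:bad}

In this section we prove Theorem~\ref{t:C}, so we assume $\Crit'(f)\ne\emptyset$. No point of~$\Crit'(f)$ is periodic. Hence there is $\rho_2\le\rho_1$ such that the disks $B(c,\rho_2)$, $c\in\Crit'(f)$, are disjoint, each contains only one critical point, and none meets its own image by~$f^m$ for $1\le m<m_0$. For disks contained in one of these, \eqref{e:return} holds for pull-backs of every order $m\ge1$.

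\subsection{Balanced radii}
Without backward contraction, a pull-back of a disk around one critical point can be large compared with a disk of the same size around another. So we first choose a separate scale at each critical point.

\begin{defi}
Given $A\ge100$, a family of radii $(r_c)_{c\in\Crit'(f)}$ with $0<Ar_c\le\rho_2$ is \emph{$A$-balanced} if, for all~$c$ and~$c'$, every pull-back of $B(c',Ar_{c'})$ of positive order that meets $B(c,Ar_c)$ has diameter at most~$r_c/A$.
\end{defi}

\begin{lemm}\label{l:balanced}
If~$q$ is small enough in terms of~$d$ and~$A$, there are arbitrarily small $A$-balanced families.
\end{lemm}

\begin{proof}
For two disks write $B\prec B'$ if $f^i(B)\subset B'$ for some $i\ge0$. This relation is transitive. By Lemma~\ref{l:spread}, for each $\lambda\ge1$ there is $\lambda'=\lambda'(d,\lambda)$ such that the following holds for $c,c'\in\Crit'(f)$ and all small~$r'$:
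\begin{equation}\label{e:threat}
\begin{array}{l}
\text{if a pull-back of $B(c',r')$ meets $B(c,\lambda r)$ and has diameter}\\
\text{at least $r/\lambda$, then $B(c,\lambda r)\prec B(c',\lambda'r')$.}
\end{array}
\end{equation}
In particular, $B(c,r)\prec B(c',r')$ implies $B(c,\lambda r)\prec B(c',\lambda'r')$. Let~$A'$ be the constant corresponding to $\lambda=A$, and put $A_1:=2AA'$.

Fix a small $r_*>0$. A \emph{path} is a sequence of disks $B(c_0,s_0),\dots,B(c_k,s_k)$, with distinct centers in~$\Crit'(f)$, such that $s_0\le r_*$ and $B(c_{j+1},s_{j+1})\prec B(c_j,A_1s_j)$ for $j<k$. Let~$r_c$ be the supremum of the last radii of the paths whose last center is~$c$. Paths have at most~$p$ terms. So, by part~1 of Lemma~\ref{l:Mane}, all radii occurring in paths tend to zero with~$r_*$.

Suppose that a path ends with~$B(c',s')$, and that $B(c,s)\prec B(c',A_1s')$ with $c\ne c'$. We claim that $s\le r_c$. If~$c$ does not occur in the path, we can append~$B(c,s)$ to it. Suppose instead that $c=c_j$. Applying~\eqref{e:threat} at most~$p$ times, we get $B(c,s)\prec B(c,A_2s_j)$, with~$A_2$ depending only on~$d$ and~$A$. The iterate involved has positive order, since $c\ne c'$. So~\eqref{e:return} gives $s\le2qA_2s_j$, which is at most $s_j\le r_c$ when~$q$ is small. This proves the claim.

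Now let~$W$ be a pull-back of $B(c',Ar_{c'})$ of positive order that meets $B(c,Ar_c)$. If $c=c'$, then $\diam W\le2qAr_c\le r_c/A$ by~\eqref{e:return}, for small~$q$. Suppose that $c\ne c'$ and $\diam W>r_c/A$. Then~\eqref{e:threat} gives $B(c,Ar_c)\prec B(c',A_1r_{c'}/2)$. Applying the claim to a path ending with $B(c',s')$, where $s'\ge r_{c'}/2$, we get $Ar_c\le r_c$. This is a contradiction.
\end{proof}

\subsection{Construction of nice couples}
We follow the construction in~\cite[\S6]{Riv07} and~\cite[Lemma~3.13]{RivShe14}. A \emph{child} of a nice set~$V$ is a pull-back~$Y$ of positive order that contains a critical point and such that~$f(Y)$ is a univalent pull-back of~$V$.

\begin{lemm}\label{l:nice}
If~$A$ is large enough in terms of~$d$, then for every small $A$-balanced family there is a symmetric nice couple $(\hV,V)$ with
\[
B(c,r_c)\subset V^c\subset B(c,3r_c),\qquad B(c,Ar_c/4)\subset\hV^c\subset B(c,Ar_c).
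\]
Moreover, if $Y_1,Y_2,\dots$ are the children of~$V$ containing~$c$, listed by increasing order, then $\diam Y_j\le2^{1-j}r_c/A$.
\end{lemm}

\begin{proof}
Choose sets~$D^c$ and~$\hD^c$ of the form $\tB(c,\cdot)$ with
\[
B(c,r_c)\subset D^c\subset B(c,2r_c),\qquad B(c,Ar_c/4)\subset\hD^c\subset B(c,Ar_c/2).
\]
The \emph{filling} of a small connected open set is the union of the small Jordan domains bounded by curves in it. It is a topological disk whose boundary lies in the boundary of the original set.

\partn{1}
Put $\hD:=\bigcup_c\hD^c$ and $E_n:=\bigcup_{k\le n}f^{-k}(\hD)$, and let~$E_n^c$ be the component of~$E_n$ containing~$c$. We show by induction that $E_n^c\subset B(c,Ar_c/2+r_c/A)$. Let~$X$ be a component of~$f^{-1}(E_n)$, and let $k\ge1$ be least such that~$f^k(X)$ meets~$\hD$. Then $f^k(X)\subset E_n^{c'}$ for some~$c'$, so~$X$ lies in a pull-back of $B(c',Ar_{c'})$ of positive order. If~$X$ meets~$\hD^c$, it therefore has diameter at most~$r_c/A$. Since $E_{n+1}=\hD\cup f^{-1}(E_n)$, the set~$E^c_{n+1}$ is the union of~$\hD^c$ and these components. This completes the induction.

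The set $E^c:=\bigcup_nE_n^c$ is a component of $E:=\bigcup_nE_n$. Let~$\hV^c$ be its filling. Suppose that $x\in\partial\hV^c$ and $f^n(x)\in\hV^{c'}$, with $n\ge1$. Then~$f^n(x)$ lies in a Jordan domain $G\subset\hV^{c'}$ whose boundary is contained in~$E^{c'}$ and avoids the critical values of~$f^n$. The pull-back~$G'$ of~$G$ containing~$x$ is a Jordan domain of diameter at most~$r_c/A$, and $\partial G'\subset E$. The connected set~$E^c$ meets~$G'$ and is not contained in it. Hence $\partial G'\subset E^c$, and so $x\in G'\subset\hV^c$. This contradiction shows that $\hV:=\bigcup_c\hV^c$ is nice.

\partn{2}
Let~$G^c$ be the union of~$D^c$ and of all pull-backs of~$\hV$ of positive order that meet~$D^c$. Let~$V^c$ be its filling. Pull-backs of~$\hV$ are open, and are nested or disjoint. So no pull-back of positive order contains a point of~$\partial G^c$, that is, $f^n(\partial V)\cap\hV=\emptyset$ for $n\ge1$. The stated inclusions follow from balance. The sets~$E^c$ and~$G^c$ are invariant under the local deck transformations of~$f$ at~$c$, so the couple is symmetric.

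\partn{3}
Let $U\subset V$ be a domain of the first return map to~$V$, of order~$m$, and let $\hU\supset U$ be the pull-back of~$\hV$ of the same order. The sets~$f^j(\hU)$, $0\le j<m$, avoid~$\partial V$. So $\hU\subset V$, and~$f^j(\hU)$ is disjoint from~$V$ for $0<j<m$. Hence~$f^m$ has degree at most~$d$ on~$\hU$, and the modulus of~$U$ in its component of~$V$ is at least~$\lambda/d$, where $\lambda:=\min_c\mmod(\hV^c;V^c)$.

If~$Y_j$ has order~$k$, then~$f^k$ has degree at most~$d$ on~$Y_j$ and maps~$Y_{j+1}$ into such a domain~$U$. So $\mmod(Y_j;Y_{j+1})\ge\lambda/d^2$. As~$\lambda$ is large when~$A$ is large, we get $\diam Y_{j+1}\le\frac12\diam Y_j$. Finally, $\diam Y_1\le r_c/A$ by balance.
\end{proof}

\subsection{Summing over bad pull-backs}
Fix $t>0$, and put $s:=\alpha t/2$ and $\beta:=4/s$. We assume that $\theta^\alpha\le d^{-2p\beta}$.

\begin{lemm}\label{l:sum}
Let $B=B(x,R)$ be contained in~$B(c,\rho_2)$ for some $c\in\Crit'(f)$, and let $y\in B$. Then the pull-backs~$U$ of~$B$ of positive order that contain~$y$ satisfy
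\[
\sum_U(\diam(U)/R)^s\le2\,(8qC(\beta))^{s/2}.
\]
\end{lemm}

\begin{proof}
Let $0=t_0<t_1<\cdots$ be the times at which the orbit of~$y$ is in~$B$, and let~$U_j$ be the pull-back of order~$t_j$ containing~$y$. Consecutive times differ by at least~$m_0$. By Proposition~\ref{p:closing}, the hypothesis of Lemma~\ref{l:telescope} holds with radius~$2R$. Hence $\diam U_j\le4C(\beta)Rj^{-\beta}$. Also $\diam U_j\le2qR$ by~\eqref{e:return}. Take the geometric mean of these two bounds, raise it to the power~$s$ and sum over~$j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
We will choose~$A$ large and then~$q$ small, both in terms of~$d$ and~$t$. Lemmas~\ref{l:balanced} and~\ref{l:nice} then give arbitrarily small symmetric nice couples $(\hV,V)$. It remains to bound the sum over the bad pull-backs of~$V$.

When $z_n\in V$, write~$V_n(z)$ for the pull-back of~$V$ of order~$n$ containing~$z$. Call the pair~$(z,n)$ \emph{bad} if $n=0$ or~$V_n(z)$ is bad. Equivalently, $V_i(z)$ is not univalent for any $1\le i\le n$ with $z_i\in V$. So if~$(z,n)$ is bad, $i\le n$ and $z_i\in V$, then~$(z,i)$ is bad.

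Fix an integer~$n_*$. For $x\in V$, let~$\cB(x)$ be the set of bad pairs~$(z,n)$ with $z_n=x$ and $n\le n_*$, each counted with the local degree of~$f^n$ at~$z$. Put $\delta(x):=\dist(x,\partial V)$ and
\begin{gather*}
S_V:=\sup_{x\in V}\sum_{(z,n)\in\cB(x)}\diam(V_n(z))^t,\qquad
\Xi(x,r):=\sum_{(z,n)\in\cB(x)}\diam(W_n(z,r))^t,\\
S:=\sup\big\{(\delta(x)/r)^s\,\Xi(x,r):x\in V,\ 0<r\le\delta(x)/10\big\}.
\end{gather*}
The sums have a bounded number of terms, and $\diam W_n(z,r)=O(r^\alpha)$ by Lemma~\ref{l:Holder}. So~$S$ and~$S_V$ are finite. The part of the sum in the definition of the badness exponent with $n\le n_*$ is at most~$pS_V$. So it is enough to bound~$S_V$ independently of~$n_*$.

\partn{1}
We first bound~$S_V$ in terms of~$S$. The pair with $n=0$ contributes at most~$1$. Let $(z,n)\in\cB(x)$ with $n\ge1$. As~$V_n(z)$ is not univalent, there is a least $k\ge1$ such that $Y:=V_k(z_{n-k})$ contains a critical point~$c$. Then~$Y$ is a child, and $y:=z_{n-k}$ is one of the at most~$d$ preimages of~$x$ by~$f^k$ in~$Y$, counted with multiplicity. Moreover,
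\[
(z,n-k)\in\cB(y),\qquad V_n(z)\subset W_{n-k}(z,\diam Y),\qquad\delta(y)\ge r_c/2\ge10\diam Y .
\]
Summing over~$c$, $Y$ and~$y$, and using Lemma~\ref{l:nice}, we obtain
\begin{equation}\label{e:top}
S_V\le1+\eps_1S,\qquad\text{where }\eps_1:=\frac{pd\,(2/A)^s}{1-2^{-s}} .
\end{equation}

\partn{2}
We now bound~$S$. In this step~$C$ denotes constants that depend only on~$d$ and~$t$. Let $x\in V$ and $r\le\delta(x)/10$. Put $R_k:=2^kr$, and let~$k_*$ be maximal with $R_{k_*}\le\delta(x)/10$. Given $(z,n)\in\cB(x)$, let~$k$ be the least index in $\{0,\dots,k_*\}$ for which~$W_n(z,R_k)$ is not simple. If there is none, put $k=k_*$. Then
\begin{equation}\label{e:gain}
\diam W_n(z,r)\le C\,2^{-\alpha k}\diam W_n(z,R_k).
\end{equation}
This is trivial for $k\le1$. For $k\ge2$ it follows from Lemma~\ref{l:dist}, because $W_n(z,R_{k-1})$ is simple.

If~$W_n(z,R_{k_*})$ is simple, we use the inclusion $W_n(z,R_{k_*})\subset V_n(z)$. These pairs contribute at most $C(r/\delta(x))^sS_V$ to~$\Xi(x,r)$.

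Suppose now that $W:=W_n(z,R_k)$ is not simple, and put $B:=B(x,R_k)$. As in the proof of Proposition~\ref{p:step}, let~$U_j$ be the image of~$W$ that has order~$j$, and let~$j'$ be least such that~$U_{j'}$ is not simple. Some $c\in\Crit'(f)$ belongs to~$U_{j'}$ and to~$U_j$, with $1\le j<j'$. Let $j_c\ge1$ be the first time at which the orbit of~$c$ enters~$B$, and put $y_c:=f^{j_c}(c)$. The point~$y_c$ depends only on~$c$ and~$B$, and $j_c\le j$. So $U:=U_{j'-j_c}$ is a simple pull-back of~$B$, of positive order $m:=j'-j_c$, that contains~$y_c$.

The point $w:=z_{n-m}$ is one of the at most~$N$ preimages of~$x$ by~$f^m$ in~$U$, counted with multiplicity. By~\eqref{e:return} we have $\diam U\le2qR_k$. Hence $w\in V$ and
\[
(z,n-m)\in\cB(w),\qquad W\subset W_{n-m}(z,\diam U),\qquad\delta(w)\ge\delta(x)/2\ge10\diam U .
\]
Summing over~$k$, $c$, $U$ and~$w$, and using~\eqref{e:gain}, we find that these pairs contribute at most
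\[
C\sum_{k\ge0}2^{-\alpha tk}\sum_c\sum_{U\ni y_c}S\left(\frac{\diam U}{\delta(x)}\right)^s
\le C\,q^{s/2}\,S\left(\frac r{\delta(x)}\right)^s\sum_{k\ge0}2^{-sk}.
\]
Here we used Lemma~\ref{l:sum} and $\alpha t=2s$. Therefore there is $C_1=C_1(d,t)\ge1$ such that
\begin{equation}\label{e:small scales}
S\le C_1S_V+C_1q^{s/2}S .
\end{equation}

\partn{3}
Choose~$A$ so large that Lemma~\ref{l:nice} applies and $C_1\eps_1\le1/3$. Then choose~$q$ so small that Lemma~\ref{l:balanced} applies and $C_1q^{s/2}\le1/3$. Since~$S$ is finite, \eqref{e:top} and~\eqref{e:small scales} give $S\le3C_1$ and $S_V\le2$. These bounds do not depend on~$n_*$, so $\dbad(f)\le t$.
\end{proof}

\begin{thebibliography}{PRLS03}

\bibitem[CJY94]{CarJonYoc94}
L.~Carleson, P.~W. Jones, and J.-C. Yoccoz.
Julia and John.
\emph{Bol. Soc. Brasil. Mat.} 25 (1994), 1--30.

\bibitem[GS09]{GraSmi09}
J.~Graczyk and S.~Smirnov.
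Non-uniform hyperbolicity in complex dynamics.
\emph{Invent. Math.} 175 (2009), 335--415.

\bibitem[KvS09]{KozvSt09}
O.~Kozlovski and S.~van Strien.
Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials.
\emph{Proc. Lond. Math. Soc.} 99 (2009), 275--296.

\bibitem[LS10]{LiShe10}
H.~Li and W.~Shen.
On non-uniform hyperbolicity assumptions in one-dimensional dynamics.
\emph{Sci. China Math.} 53 (2010), 1663--1677.

\bibitem[Ma\~n93]{Man93}
R.~Ma\~n\'e.
On a theorem of Fatou.
\emph{Bol. Soc. Brasil. Mat.} 24 (1993), 1--11.

\bibitem[Mih11]{Mih11}
N.~Mihalache.
Julia and John revisited.
\emph{Fund. Math.} 215 (2011), 67--86.

\bibitem[Mil06]{Mil06}
J.~Milnor.
\emph{Dynamics in one complex variable}, third edition.
Princeton University Press, 2006.

\bibitem[Prz98]{Prz98}
F.~Przytycki.
Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures.
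\emph{Trans. Amer. Math. Soc.} 350 (1998), 717--742.

\bibitem[Prz05]{Prz05}
F.~Przytycki.
An improvement of J.~Rivera-Letelier result on weak hyperbolicity on periodic orbits for polynomials.
\emph{Proyecciones} 24 (2005), 277--286.

\bibitem[PRL07]{PrzRiv07}
F.~Przytycki and J.~Rivera-Letelier.
Statistical properties of topological Collet--Eckmann maps.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007), 135--178.

\bibitem[PRLS03]{PrzRivSmi03}
F.~Przytycki, J.~Rivera-Letelier, and S.~Smirnov.
Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps.
\emph{Invent. Math.} 151 (2003), 29--63.

\bibitem[RL02]{Riv02}
J.~Rivera-Letelier.
Weak hyperbolicity on periodic orbits for polynomials.
\emph{C. R. Math. Acad. Sci. Paris} 334 (2002), 1113--1118.

\bibitem[RL07]{Riv07}
J.~Rivera-Letelier.
A connecting lemma for rational maps satisfying a no-growth condition.
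\emph{Ergodic Theory Dynam. Systems} 27 (2007), 595--636.

\bibitem[RLS14]{RivShe14}
J.~Rivera-Letelier and W.~Shen.
Statistical properties of one-dimensional maps under weak hyperbolicity assumptions.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014), 1027--1083. arXiv:1004.0230.

\bibitem[ST00]{ShiTan00}
M.~Shishikura and Tan Lei.
An alternative proof of Ma\~n\'e's theorem on non-expanding Julia sets.
In \emph{The Mandelbrot set, theme and variations}, Cambridge University Press, 2000, 265--279.

\end{thebibliography}

\end{document}
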